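\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}[section]

\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb{R}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\sgn}{\operatorname{sign}}

\numberwithin{equation}{section}

\begin{document}

\title[A counterexample to F\"uredi's conjecture]{Erd\H os-Szekeres theorem in $\rr$:\\ a counterexample to F\"uredi's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We disprove F\"uredi's conjecture in every dimension $d\ge 3$ by constructing $N$ points in general position in $\rr$ of which only $o((\log N)^{d-1})$ can be in convex position.
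\end{abstract}

\maketitle

\section{Introduction}\label{sec:introd}

In 1935 Erd\H os and Szekeres \cite{ESz35} proved that a large enough set of points in the plane, with no three on a line, always contains the vertices of a convex $n$-gon. They also observed that the same phenomenon occurs in higher dimensions. A finite set in $\rr$ is in {\sl general position} if no hyperplane contains $d+1$ of its points, and it is in {\sl convex position} if each of its points is a vertex of its convex hull. Let $\ES_d(n)$ be the least $N$ such that any $N$ points in general position in $\rr$ include $n$ in convex position.

\smallskip
How fast does $\ES_d(n)$ grow when $d\ge 3$ is fixed? K\'arolyi and Valtr \cite{KarVal} constructed $N$-point sets in which at most $O((\log N)^{d-1})$ points are in convex position, and this has remained the best known construction. According to a conjecture of F\"uredi (see \cite{KarVal}, \cite[Section 3.1]{Mat}, \cite{MubSuk}, and \cite{BKP}) it is optimal up to a constant factor, that is,
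\begin{equation}\label{eq:furedi}
\ES_d(n)=2^{\Theta\left(n^{1/(d-1)}\right)}.
\end{equation}
This is true in the plane. Our main result is that it is false in every higher dimension.

\begin{theorem}\label{th:points} Assume $d\ge 3$. There is a constant $C_d$ such that for every large enough $N$ there is a set of $N$ points in general position in $\rr$ in which every subset in convex position has size at most
\begin{equation}\label{eq:main}
C_d\,\frac{(\log N)^{d-1}}{\sqrt{\log\log\log N}}.
\end{equation}
Consequently, for some $c_d>0$ and all large $n$,
\[
\log \ES_d(n)\ge c_d\, n^{\frac 1{d-1}}(\log\log n)^{\frac 1{2d-2}}.
\]
\end{theorem}

B\'ar\'any, Kalai, and P\'or \cite{BKP} extended the Erd\H os-Szekeres theorem from points to flats. In their terminology hyperplanes in $\rr$ are in {\sl convex position} if each of them contains a facet of one and the same $d$-dimensional polytope. They are in {\sl general position} if any $d$ of them have exactly one common point and no $d+1$ have a common point. Our construction carries over to this setting.

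\begin{theorem}\label{th:hyper} Assume $d\ge 3$. For every large enough $N$ there is a family of $N$ hyperplanes in general position in $\rr$ in which every subfamily in convex position has size at most twice the quantity {\rm (\ref{eq:main})}.
\end{theorem}

Like the sets in \cite{KarVal}, ours are obtained by repeatedly replacing a point with two very close points. If all points of the same step are split in the same direction, and these directions are generic, then $m$ steps give $2^m$ points whose convex hull is a zonotope with $\Theta(m^{d-1})$ vertices. The new idea is to let the direction in which a point is split depend on its ancestry. For each point we keep a collection of scores, and we only use directions whose scores are small. For a typical point the scores behave like random walks, so enough directions remain available. Along a subset in convex position, however, the scores acquire a drift, and this limits the size of the subset.

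\smallskip
For the history of the problem and its many variants we refer to \cite{MorSol} and \cite{Mat}.

\bigskip
\section{Background and preparations}\label{sec:backg}

In the plane $\ES_2(n)\ge 2^{n-2}+1$ by \cite{ESz61}, and Suk \cite{Su} proved that $\ES_2(n)=2^{n+o(n)}$. The error term was improved in \cite{HMPT}, and recently to $O(n^{1/3})$ in \cite{HSS}. A generic projection shows that $\ES_d(n)\le \ES_2(n)$. The first substantial improvement of this bound is due to Pohoata and Zakharov \cite{PZ}, who proved $\ES_d(n)=2^{o(n)}$ for $d\ge 3$. Theorem~\ref{th:points} does not change the power of $n$ in (\ref{eq:furedi}), and we do not claim that its extra factor is best possible. The proofs below use none of these results.

\smallskip
Throughout the paper $d\ge 3$ is fixed and $D=d-1$. Constants, including those implied by $O(\cdot)$, may depend on $d$. Logarithms are to base $2$, $[n]=\{1,\ldots,n\}$, and $uw$ is the scalar product of $u,w\in\rr$.

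\smallskip
A {\sl decision tree} over a finite set $\Lambda$ is a finite rooted tree in which every inner node $v$ has a label $\la(v)\in\Lambda$ and two children, marked $+1$ and $-1$. We require that no label occurs twice on a path from the root. If the leaf $x$ lies below $v$, then $x_v\in\{\pm1\}$ is the mark of the child of $v$ that leads to $x$.

Let $Y$ be a nonempty set of leaves. An inner node is a {\sl fork} of $Y$ if both of its children lead to elements of $Y$. Every function $\sigma:\Lambda\to\{\pm1\}$ defines a {\sl walk} starting at the root. At a fork $v$ the walk goes to the child marked $\sigma(\la(v))$, and at any other inner node it goes to the only child that leads to $Y$. It ends at an element of $Y$, which we call the {\sl winner} and denote by $Y(\sigma)$. Thus $x\in Y$ is the winner if and only if $x_v=\sigma(\la(v))$ for all forks $v$ above $x$.

\smallskip
The following lemma turns trees into point sets. It is a form of the doubling procedure of \cite{KarVal}.

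\begin{lemma}\label{l:points} Assume $T$ is a decision tree over $\Lambda$, $|\Lambda|\ge d$, and $w_\la\in\rr$ $(\la\in\Lambda)$ are vectors, any $d$ of which are linearly independent. For $u\in\rr$ orthogonal to none of them set $\sigma_u(\la)=\sgn uw_\la$. Then there are distinct points $p_x\in\rr$ in general position, one for each leaf $x$, with the following property. If $\{p_x:x\in Y\}$ is in convex position, then every $x\in Y$ equals $Y(\sigma_u)$ for some such $u$.
\end{lemma}

{\bf Proof.} Let $|v|$ be the depth of the node $v$ and $h$ the largest depth of a leaf. For $\eps>0$ set
\[
p_x=e_x+\sum_{v \mbox{\scriptsize\ above } x}\eps^{|v|}x_vw_{\la(v)},
\]
where the vectors $e_x$ have length at most $\eps^h$ and are chosen so that the points are distinct and in general position. There are finitely many sets $Y$. So it suffices to prove the conclusion for a set $Y$ which is in convex position for a sequence of values $\eps\to0$.

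Fix $x\in Y$. Along this sequence there are unit vectors $u_\eps$ with $u_\eps(p_x-p_{x'})\ge0$ for all $x'\in Y$, and we may assume $u_\eps\to u$. If $v$ is a fork above $x$, choose $x'\in Y$ below $v$ with $x'_v=-x_v$. Then $\eps^{-|v|}(p_x-p_{x'})\to 2x_vw_{\la(v)}$, and so $x_v\,uw_{\la(v)}\ge0$. The vectors $w_\la$ orthogonal to $u$ are at most $d-1$ in number, hence linearly independent, and the forks above $x$ have distinct labels. Therefore a small change of $u$ makes all these inequalities strict and leaves $u$ orthogonal to no $w_\la$. Then $x=Y(\sigma_u)$. \qed

\smallskip
The main part of the construction takes place in the plane. The labels there are non-vertical lines, which we identify with affine functions $\ell:\R\to\R$. For a point $p\in\R^2$ lying on none of the lines we set $\sigma_p(\ell)=1$ if $p$ is above $\ell$, and $\sigma_p(\ell)=-1$ otherwise.

A {\sl word} is a finite sequence of digits from $\{0,1,\ldots,D-1\}$. In a {\sl random word} the digits are independent, and each is the sum of $D-1$ independent fair $0$--$1$ variables. For $d=3$ this is just a uniformly random $0$--$1$ sequence.

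\begin{theorem}\label{th:plane} There is a constant $C=C(d)$ such that for every integer $G\ge1$ there are a positive integer $A\le 2^{2^{CG}}$ and a linear function $t:\R^G\to\R$ with the following property. For a word $\tau$ of length $G$ let $V_\tau$ be the vertical line with abscissa $t(\tau)$. Then for every integer $H\ge 2^{2^{CG}}$ there are a set $\LL$ of $GAH$ non-vertical lines and a decision tree $T$ over $\LL$ such that
\begin{enumerate}[{\rm (1)}]
\item no two lines of $\LL$ meet on any $V_\tau$,
\item $T$ has at least $2^{GH/16}$ leaves,
\item for every nonempty set $Y$ of leaves and every $\kappa\in\{\pm1\}$, the number $\nu_\kappa(Y,\tau)$ of distinct winners $Y(\kappa\sigma_p)$, as $p$ runs over the points of $V_\tau$ lying on no line of $\LL$, satisfies
\[
\nu_\kappa(Y,\tau)\le 3GH \mbox{ for all }\tau, \quad\mbox{and}\quad \E\,\nu_\kappa(Y,\tau)\le C\sqrt G\,H,
\]
where the expectation is over a random word $\tau$ of length $G$.
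\end{enumerate}
\end{theorem}

For comparison, take a complete tree of depth $GH$ whose labels depend only on the depth, and let $Y$ consist of all leaves. Then each of its $GH$ lines changes the winner on every $V_\tau$. The point of Theorem~\ref{th:plane} is the saving of a factor $\sqrt G$ on average, for every $Y$.

\bigskip
\section{Proof of Theorem~\ref{th:points}}\label{sec:proofofmain}

Take $G,A,t,H,\LL,T$ as in Theorem~\ref{th:plane}. The values of $G$ and $H$ will be specified at the end. Set $B=2^GA^D$, and let $\beta_1,\ldots,\beta_B$ be a list in which every element of $\{0,1\}^G$ occurs $A^D$ times, ordered so that $t(\beta_1)\le\ldots\le t(\beta_B)$. The sum of $D-1$ members of the list is a word of length $G$. If the members are chosen uniformly and independently, it is a random word.

Choose reals $s_1<\ldots<s_B$ with $s_j$ very close to $t(\beta_j)$. By property (1) and the linearity of $t$ we can do this so that, for any $i_1,\ldots,i_{D-1}\in[B]$, the values of the lines of $\LL$ at the two abscissas
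\begin{equation}\label{eq:order}
s_{i_1}+\ldots+s_{i_{D-1}} \quad\mbox{and}\quad t(\beta_{i_1}+\ldots+\beta_{i_{D-1}})
\end{equation}
come in the same strict order.

\smallskip
We stack $B$ layers of the tree $T$: attach a copy of $T$ to every leaf of $T$, then a copy to every new leaf, and so on. In the $j$th layer the label $\ell$ is replaced by $(j,\ell)$. The result is a decision tree $T^B$ over $[B]\times\LL$. Its leaves are the sequences $(x_1,\ldots,x_B)$ of leaves of $T$, so there are at least $2^{BGH/16}$ of them.

Winners in $T^B$ can be found one coordinate at a time. Given $\sigma:[B]\times\LL\to\{\pm1\}$, write $\sigma^j=\sigma(j,\cdot)$. Let $Y_{x_1\ldots x_{j-1}}$ be the set of $j$th coordinates of those members of $Y$ that begin with $x_1,\ldots,x_{j-1}$. Then $Y(\sigma)=(x_1,\ldots,x_B)$ where
\begin{equation}\label{eq:winner}
x_j=Y_{x_1\ldots x_{j-1}}(\sigma^j) \quad\mbox{for } j\in[B].
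\end{equation}

Next we choose the vectors. Those of layer $j$ lie very close to the point $(1,s_j,\ldots,s_j^D)$ of the moment curve.

\begin{lemma}\label{l:vectors} There are vectors $w_{j,\ell}\in\rr$ $(j\in[B],\ \ell\in\LL)$, any $d$ of them linearly independent, with the following property. Assume $J=\{j_1<\ldots<j_D\}\subset[B]$ and $\ell_1,\ldots,\ell_D\in\LL$, and set $\tau^r=\sum_{i\ne r}\beta_{j_i}$. Then there is a vector $u\ne0$, orthogonal to $w_{j_1,\ell_1},\ldots,w_{j_D,\ell_D}$, such that
\begin{enumerate}[{\rm (i)}]
\item $\sgn uw_{j,\ell}=(-1)^{|\{r\,:\,j_r>j\}|}$ for all $j\notin J$ and $\ell\in\LL$,
\item $\sgn uw_{j_r,\ell}=\sgn\big(\ell_r(t(\tau^r))-\ell(t(\tau^r))\big)$ for all $r\in[D]$ and $\ell\ne\ell_r$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Identify $u=(u_0,\ldots,u_D)\in\rr$ with the polynomial $u(s)=\sum_0^Du_is^i$. For a small $\eta>0$ and a line $\ell(\xi)=\alpha\xi+\alpha'$ define $w_{j,\ell}$ by
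\[
uw_{j,\ell}=u(s_j)-\eta\big(\alpha(-u_{D-1}-s_ju_D)+\alpha'u_D\big)\quad\mbox{for all } u\in\rr.
\]
If $u$ is monic, meaning $u_D=1$, this reads
\[
uw_{j,\ell}=u(s_j)-\eta\,\ell(-u_{D-1}-s_j).
\]

For $\eta=0$ the $D$ equations $uw_{j_r,\ell_r}=0$ form a nonsingular linear system for a monic $u$, with solution $\prod_r(s-s_{j_r})$. So for small $\eta$ they have a unique monic solution $u$, and it tends to this product as $\eta\to0$. For $j\notin J$ we get $uw_{j,\ell}\to\prod_r(s_j-s_{j_r})$, which gives (i). Further,
\[
uw_{j_r,\ell}=uw_{j_r,\ell}-uw_{j_r,\ell_r}=\eta\big(\ell_r(\xi)-\ell(\xi)\big),\quad\mbox{where } \xi=-u_{D-1}-s_{j_r}.
\]
Here $\xi\to\sum_{i\ne r}s_{j_i}$, so (ii) follows from (\ref{eq:order}).

Fix an $\eta>0$ that works for all $J$ and $\ell_1,\ldots,\ell_D$. Conditions (i) and (ii) are finitely many strict inequalities, and each $u$ depends continuously on the vectors. So they survive a small perturbation that makes any $d$ of the vectors linearly independent. \qed

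\begin{lemma}\label{l:count} For every nonempty set $Y$ of leaves of $T^B$, the number of distinct winners $Y(\sigma_u)$ is $O\big((BGH)^D/\sqrt G\big)$.
\end{lemma}

{\bf Proof.} The hyperplanes $w_{j,\ell}^\perp$ cut $\rr$ into open cones, which we call chambers, and $\sigma_u$ is constant on each chamber. The closure of a chamber is a pointed cone, so it has an extreme ray. This ray is orthogonal to exactly $D$ of the vectors, and it lies in the closure of $2^D$ chambers. We distinguish two kinds of rays.

Suppose first that two of the $D$ vectors belong to the same layer. There are at most $2B^{D-1}|\LL|^D$ such rays. By the choice of $B$, the number of chambers adjacent to them is at most
\begin{equation}\label{eq:few}
2^{D+1}B^{D-1}(GAH)^D=2^{D+1-G}(BGH)^D.
\end{equation}

Every other ray is spanned by $\kappa u$, where $\kappa\in\{\pm1\}$ and $u$ is one of the vectors given by Lemma~\ref{l:vectors}. Fix $\kappa$ and $J$, let $\ell_1,\ldots,\ell_D$ vary, and consider the sign function $\sigma$ of a chamber adjacent to one of the resulting rays. We count the possible winners using (\ref{eq:winner}).

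For $j\notin J$ condition (i) says that $\sigma^j$ is a constant function determined by $\kappa$ and $J$. So $x_j$ is determined by the earlier coordinates. For $j<j_1$ this constant is $\kappa(-1)^D$. Hence $x_1,\ldots,x_{j_1-1}$ depend only on $\kappa$ and $j_1$, and so does the set
\[
Y^{\kappa,j_1}:=Y_{x_1\ldots x_{j_1-1}}.
\]
It is essential that this set does not depend on $j_2,\ldots,j_D$.

For $j=j_r$ condition (ii) says that $\sigma^j=\kappa\sigma_p$, where $p\in V_{\tau^r}$ lies just above or just below $\ell_r$. So there are at most $\nu_\kappa(Y^{\kappa,j_1},\tau^1)$ possibilities for $x_{j_1}$. For $r\ge2$ there are at most $3GH$ possibilities for $x_{j_r}$ once the earlier coordinates are known.

We now sum over $\kappa$ and $J$, and we enlarge the sum by letting $j_2,\ldots,j_D$ run independently over all of $[B]$. The number of winners that come from rays of the second kind is at most
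\[
(3GH)^{D-1}\sum_{\kappa,j_1}\ \sum_{j_2,\ldots,j_D\in[B]}\nu_\kappa\big(Y^{\kappa,j_1},\beta_{j_2}+\ldots+\beta_{j_D}\big).
\]
The inner sum equals $B^{D-1}\E\,\nu_\kappa(Y^{\kappa,j_1},\tau)$ for a random word $\tau$. By property (3) the whole expression is at most $2B^D(3GH)^{D-1}C\sqrt G\,H$. Together with (\ref{eq:few}) this proves the lemma. \qed

\medskip
{\bf Proof} of Theorem~\ref{th:points}. Let $m=\log N$ and $G=\lfloor c\log\log m\rfloor$, where $c=c(d)>0$ is small. As $B\le 2^G2^{D2^{CG}}$, we have $BG\,2^{2^{CG}}\le m$ for large $N$. So $H=\lceil 16m/(BG)\rceil$ is admissible in Theorem~\ref{th:plane}, and $16m\le BGH\le17m$.

Lemma~\ref{l:points}, applied to $T^B$ and the vectors of Lemma~\ref{l:vectors}, gives at least $2^{BGH/16}\ge N$ points in general position. Keep $N$ of them. If a subset is in convex position, then all of its leaves are winners. By Lemma~\ref{l:count} its size is $O(m^D/\sqrt{\log\log m})$, which is (\ref{eq:main}). The bound on $\ES_d(n)$ follows because (\ref{eq:main}) is less than $n$ when $m=\lceil c_d(n\sqrt{\log\log n})^{1/D}\rceil$, $c_d$ is small, and $n$ is large. \qed

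\bigskip
\section{Proof of Theorem~\ref{th:plane}}\label{sec:plane}

We first define the lines, then build the tree by a random process, and finally count the winners. Set
\[
K=D^G,\quad A=2^{24K^3},\quad Q=8DA,\quad \Delta_0=1,\quad \Delta_g=Q^{-g}\Delta_{g-1}\ \ (g\in[G]),
\]
and define $t(\tau)=\sum_1^G\tau_g\Delta_g$. We write $\tau_{<g}$ for the word formed by the first $g-1$ digits of $\tau$. For a word $\rho$ of length $g-1$, where $g\in[G]$, let
\[
z(\rho)=\sum_{h<g}\rho_h\Delta_h/\Delta_{g-1}.
\]
This is an integer between $0$ and $Q^{G^2}$, and different words of the same length give different integers. We choose $C$ so large that $AQ^{G^2}\le 2^{2^{CG}}$ for all $G$. Then $H\ge Az(\rho)$ for every $\rho$.

For $g\in[G]$, $a\in[A]$ and $b\in\Z$ the line $\ell=(g,a,b)$ is given by
\[
\ell(\xi)=b+a\,\frac{\xi-\Delta_g/2}{\Delta_{g-1}}.
\]
We call $g$ its {\sl generation}. Let $\LL$ be the set of these lines with $b\in[H]$. The remaining lines are auxiliary, and serve only to avoid boundary effects in the random process.

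\begin{fact}\label{f:height} If $\ell=(g,a,b)$ and $\tau$ is a word of length $G$, then
\[
\ell(t(\tau))=b+az(\tau_{<g})+e,\quad\mbox{where}\quad \tfrac14Q^{-g}\le|e|\le\tfrac18Q^{1-g}.
\]
Moreover, $e<0$ if and only if $\tau_g=0$.
\end{fact}

The {\bf proof} is a direct computation: $e=aQ^{-g}(\tau_g-\frac12+r)$, where $r=\sum_{h>g}\tau_h\Delta_h/\Delta_g$ lies in $[0,\frac14]$, and $AD=Q/8$. \qed

\smallskip
For a fixed $\tau$ the distance of $\ell(t(\tau))$ from the nearest integer determines $g$. The formula for $e$ then determines $a$, and the nearest integer determines $b$. So $|\LL|=GAH$, and property (1) holds.

\smallskip
A {\sl site} of generation $g$ is a pair $(\rho,y)$, where $\rho$ is a word of length $g-1$ and $y\in\Z$. We call $y$ its {\sl row}. One can picture the site as a short horizontal segment at height $y$ that meets the verticals $V_\tau$ with $\tau_{<g}=\rho$. The line $(g,a,b)$ {\sl covers} the $D^{g-1}$ sites $(\rho,b+az(\rho))$ of generation $g$. Fact~\ref{f:height} has the following immediate consequence.

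\begin{fact}\label{f:sign} Assume $p=(t(\tau),y)$ with $y\in\Z$, and $\ell$ is a line of generation $g$. If $\ell$ does not cover $(\tau_{<g},y)$, then $\sigma_p(\ell)$ depends only on $\ell$, $y$ and $\tau_{<g}$. If it does, then $\sigma_p(\ell)=1$ for $\tau_g=0$ and $\sigma_p(\ell)=-1$ for $\tau_g\ne0$.
\end{fact}

Let $q=2^{1-D}\le\frac12$ be the probability that a digit of a random word is $0$. Set $\chi(0)=1-q$, and $\chi(c)=-q$ for the other digits $c$. For a random digit $c$ we have
\begin{equation}\label{eq:chi}
\E\,\chi(c)=0\quad\mbox{and}\quad \E\,|\chi(c)|=2q(1-q)\ge q.
\end{equation}

Give every line an independent fair sign $\omega(\ell)\in\{\pm1\}$. For $g=1,\ldots,G$ in turn we are going to select a set $\M_g$ of lines of generation $g$ which covers no site twice. These sets define a {\sl score} $S(\rho,y)$ for every word $\rho$ of length at most $G$ and every $y\in\Z$. The score is $0$ for the empty word. For a site $(\rho,y)$ of generation $g$ and a digit $c$,
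\[
S(\rho c,y)=\begin{cases} S(\rho,y)+\omega(\ell)\chi(c) &\mbox{if $\ell\in\M_g$ covers $(\rho,y)$,}\\ S(\rho,y) &\mbox{if no line of $\M_g$ covers $(\rho,y)$.}\end{cases}
\]
Here $\rho c$ is the word $\rho$ followed by $c$. A site is {\sl alive} if its score is at most $2\sqrt G$ in absolute value.

\begin{lemma}\label{l:select} Using random coins that are independent of the signs, one can select $\M_1,\ldots,\M_G$ so that for every $g$
\begin{enumerate}[{\rm (a)}]
\item $\M_g$ is determined by the coins and the signs of the lines in $\M_1\cup\ldots\cup\M_{g-1}$,
\item in every outcome the lines of $\M_g$ cover only sites that are alive, and they cover no site twice,
\item $\E\,|\M_g\cap\LL|\ge H/16$.
\end{enumerate}
\end{lemma}

{\bf Proof.} We use a simple version of R\"odl's nibble \cite{Ro}, choosing the slopes so that the relevant events are exactly independent. The coins are independent uniform variables on $[0,1]$. There are $K+1$ of them for every site and every line, and each is used at most once.

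Let $Z_y$ consist of the coins of the sites in row $y$, together with the coins and signs of the lines with $b=y$. The collections $Z_y$ are independent. For a finite $I\subset\Z$, a random variable attached to a site in row $y$ is called {\sl $I$-local} if it is a function of $(Z_{y+i})_{i\in I}$. We maintain a non-random set $I$, initially $\{0\}$, such that all variables attached to sites so far are $I$-local. Set $M=4^K$ and $\gamma=1/(2K)$. Each generation will consist of $K$ rounds, and each round will multiply $|I|$ by at most $M^4$. So $|I|\le M^{4GK}$ at all times.

\smallskip
Assume $\M_1,\ldots,\M_{g-1}$ have been selected. The score of a fixed site of generation $g$ is a sum of $g-1$ terms, each at most $1$ in absolute value. By (a) the $h$th term has mean zero conditionally on the coins and on the signs of the generations before $h$, and these data determine the earlier terms. Hence the square of the score has mean at most $G$, and the site is alive with probability at least $\frac34$.

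We declare a site {\sl available} if it is alive and one of its coins succeeds. The success probability is chosen so that the site is available with probability exactly $\frac12$. More generally, we will arrange that after $i\le K$ rounds every site is available with probability exactly
\[
\theta=\tfrac12(1-\gamma)^i\ge\tfrac14.
\]

Here is one round. Let $k=D^{g-1}\le K$ be the number of sites covered by a line. Let $\Gamma$ be the set of differences $z(\rho)-z(\rho')$ over words of length $g-1$, so that $0\in\Gamma$ and $|\Gamma|\le K^2\le M$. Put $a_0=0$ and choose distinct non-random $a_1,\ldots,a_M\in[A]$, one after the other, so that
\begin{equation}\label{eq:slopes}
a_j\de-a_{j'}\de'\notin I-I\quad\mbox{whenever } 0\le j'<j,\ \ \de,\de'\in\Gamma,\ \ \de\ne0.
\end{equation}
This is possible, as the number of excluded values at each step is at most
\[
M+M^3|I|^2\le M^{12GK}=2^{24GK^2}<A.
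\]
In this round we only consider the lines $(g,a_j,b)$ with $j\in[M]$ and $b\in\Z$. Every site of generation $g$ is covered by $M$ of them.

Suppose two different lines of the round cover the same site, in row $y$. Then they have different slopes, and their other sites lie in rows $y+a_j\de$ and $y+a_{j'}\de'$ with $j\ne j'$ and $\de,\de'\in\Gamma\setminus\{0\}$. By (\ref{eq:slopes}) the two lines together cover $2k-1$ sites, and the rows of any two of these differ by a number outside $I-I$. (For two sites on the same line take $j'=0$ in (\ref{eq:slopes}).) Since availability is $I$-local, these $2k-1$ sites are available independently of each other. In particular this holds for the $k$ sites of a single line.

A line is {\sl proposed} if all of its sites are available and a fresh coin of the line succeeds, the success probability being $\gamma/(M\theta^{k-1})\le1$. A proposed line is {\sl accepted}, and put into $\M_g$, if it shares no site with another line proposed in this round. Each line is proposed with probability $\gamma\theta/M$. Given that it is proposed, each of the at most $kM$ other lines that share a site with it is proposed with probability $\gamma/M$. As $k\gamma\le\frac12$, the line is accepted with probability at least $\gamma\theta/(2M)$. The round involves $MH$ lines of $\LL$, so the expected number of accepted ones is at least
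\begin{equation}\label{eq:gain}
H\gamma\theta/2\ge H/(16K).
\end{equation}

At the end of the round all sites of all proposed lines become unavailable. Given that a site was available, this happens to it with probability at most $M\cdot\gamma/M=\gamma$. So it remains available with probability at least $\theta(1-\gamma)$. Using a fresh coin of the site, we discard it with the probability needed to make this exactly $\theta(1-\gamma)$.

It remains to update $I$. Let $F=\{a_j\de:j\in[M],\ \de\in\Gamma\}$, so $0\in F$ and $|F|\le M^2$. If a line covers a site in row $y$, then all of its sites have rows in $y+F$. Its parameter $b$ lies in $y+F$ too, because $b$ is the row of its site with $\rho=0\ldots0$. Therefore the new availability of a site is $(I+F+F)$-local. So are the accepted line covering the site, if there is one, and the sign of that line. We replace $I$ by $I+F+F$, which multiplies its size by at most $M^4$.

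\smallskip
After $K$ rounds $\M_g$ is complete, and the new scores are $I$-local. Conditions (a) and (b) hold by construction, and (c) follows from (\ref{eq:gain}). \qed

\smallskip
By (c) we can fix all coins, and the signs of all lines outside $\LL$, in such a way that $\sum_g|\M_g\cap\LL|$ has mean at least $GH/16$ over the signs of the lines in $\LL$. The tree $T$ is now defined as follows. It asks for the signs of the lines in $\M_1\cap\LL$, one at a time, following a fixed ordering of $\LL$. By (a) the answers determine $\M_2$. The tree then asks for the signs of the lines in $\M_2\cap\LL$, and so on up to generation $G$. The label of a node is the line asked about, and its children correspond to the two answers.

Random signs lead to a given leaf of depth $h$ with probability $2^{-h}$. So, writing $h$ for the depth of the leaf reached, the number of leaves is $\E\,2^h\ge2^{\E h}\ge2^{GH/16}$. This is property (2).

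Every leaf $x$ determines sets $\M_1,\ldots,\M_G$ and scores, which we denote by $S_x(\rho,y)$. By (b) a score can only change at a site that is alive, and it changes by at most $1$. Consequently
\begin{equation}\label{eq:score}
|S_x(\rho,y)|\le2\sqrt G+1\le 3\sqrt G\quad\mbox{for all } x,\ \rho \mbox{ and } y.
\end{equation}

\smallskip
To prove property (3) fix $Y$ and $\kappa$. By the {\sl walk of a point} $p$ we mean the walk defined by $Y$ and $\kappa\sigma_p$. For a word $\tau$ of length $G$ and $y\in\Z$, call $g\in[G]$ {\sl critical} for $(\tau,y)$ if the walk of $(t(\tau),y)$ passes through a fork whose label covers the site $(\tau_{<g},y)$. Let $f(\tau,y)$ be the number of critical $g$.

\begin{lemma}\label{l:changes} $\nu_\kappa(Y,\tau)\le1+\sum_{y=1}^{2H}f(\tau,y)$ for every word $\tau$ of length $G$.
\end{lemma}

{\bf Proof.} Move a point upwards along $V_\tau$. It crosses the lines of $\LL$ one at a time. Suppose the winner changes at $\ell=(g,a,b)$, and let $p'\in V_\tau$ lie just below $\ell$. Then the walk of $p'$ passes through a fork $v$ with label $\ell$. Set $y=b+az(\tau_{<g})$, so that $y\in[2H]$ and $\ell$ covers $(\tau_{<g},y)$. Let $p=(t(\tau),y)$.

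By Fact~\ref{f:height} the line $\ell$ meets $V_\tau$ within $\frac18Q^{1-g}$ of $p$. A label above $v$ is of one of two types. If it is of an earlier generation, then it meets $V_\tau$ at distance at least $\frac14Q^{1-g}$ from $p$. Otherwise it belongs to the same set $\M_g$ as $\ell$. Then it does not cover $(\tau_{<g},y)$, and it meets $V_\tau$ at distance at least $\frac78$ from $p$. In neither case does it separate $p$ from $p'$.

So the walk of $p$ also passes through $v$, and $g$ is critical for $(\tau,y)$. By (b) only one label on this walk covers $(\tau_{<g},y)$. Hence different changes of the winner give different pairs $(g,y)$. \qed

\begin{lemma}\label{l:drift} For every $y\in\Z$ and a random word $\tau$ of length $G$ we have $\E\,f(\tau,y)\le3\sqrt G/q$.
\end{lemma}

{\bf Proof.} Let $p=(t(\tau),y)$ and $x=Y(\kappa\sigma_p)$. Note that the leaf $x$ depends on $\tau$. We have $S_x(\tau,y)=X_1+\ldots+X_G$, where $X_g=\omega(\ell)\chi(\tau_g)$ if some $\ell\in\M_g$ covers $(\tau_{<g},y)$, and $X_g=0$ otherwise. Here $\M_g$ and $\omega(\ell)$ are those belonging to $x$.

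Condition on $\tau_{<g}=\rho$. By Fact~\ref{f:sign} this fixes $\sigma_p$ on all lines of generation less than $g$. So it fixes the part of the walk of $p$ that deals with these generations, and hence the set $\M_g$. If no line of $\M_g$ covers $(\rho,y)$, then $X_g=0$ and $g$ is not critical. Otherwise exactly one line $\ell\in\M_g$ covers it. By Fact~\ref{f:sign} again, $\sigma_p$ is fixed on all other lines of $\M_g\cap\LL$. So if $\ell\in\LL$, the walk arrives at the same node $v$ with label $\ell$ whatever the digits $\tau_g,\ldots,\tau_G$ are.

If $\ell\notin\LL$, or if $v$ is not a fork, then $g$ is not critical and $\omega(\ell)$ does not depend on these digits. By (\ref{eq:chi}) the conditional mean of $X_g$ is $0$.

If $v$ is a fork, then $g$ is critical and $\omega(\ell)=\kappa\sigma_p(\ell)=\kappa\sgn\chi(\tau_g)$. Thus $X_g=\kappa|\chi(\tau_g)|$, and its conditional mean is $2\kappa q(1-q)$.

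Averaging over $\rho$ and summing over $g$ we get
\[
\E\,S_x(\tau,y)=2\kappa q(1-q)\,\E\,f(\tau,y).
\]
The lemma follows from (\ref{eq:chi}) and from (\ref{eq:score}), which holds for every leaf. \qed

\smallskip
As $f(\tau,y)\le G$, Lemma~\ref{l:changes} gives $\nu_\kappa(Y,\tau)\le1+2GH\le3GH$. The two lemmas together give $\E\,\nu_\kappa(Y,\tau)\le1+6\sqrt G\,H/q$. This is property (3), provided $C\ge7/q$. \qed

\bigskip
\section{Proof of Theorem~\ref{th:hyper}}\label{sec:hyper}

We apply the usual duality between points and hyperplanes to the set $X$ from Theorem~\ref{th:points}. After a generic rotation, any $d$ points of $X$ remain affinely independent when their last coordinates are deleted. For $p=(p_1,\ldots,p_d)\in X$ let $h_p$ be the graph of the affine function
\[
\varphi_p(\xi)=p_1\xi_1+\ldots+p_{d-1}\xi_{d-1}+p_d,\qquad \xi\in\R^{d-1}.
\]
Then any $d$ of the hyperplanes $h_p$ have exactly one common point. A common point of $d+1$ of them would give a hyperplane containing $d+1$ points of $X$. So the $N$ hyperplanes are in general position.

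Assume each $h_p$ with $p\in Y\subset X$ contains a facet of a $d$-dimensional polytope $P$. Then $P$ lies either above or below each of these hyperplanes, and this splits $Y$ into two parts $Y^+$ and $Y^-$. Take $p\in Y^+$, and let $(\xi,\varphi_p(\xi))$ be a point in the relative interior of the facet $P\cap h_p$. This point lies strictly above $h_{p'}$ for every other $p'\in Y^+$, that is, $\varphi_p(\xi)>\varphi_{p'}(\xi)$. So $p$ is the only point of $Y^+$ that maximizes the scalar product with $(\xi,1)$. Hence $Y^+$ is in convex position, and in the same way so is $Y^-$. By Theorem~\ref{th:points} each of them has size at most (\ref{eq:main}). \qed

\bigskip
\end{document}
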